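\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\RS}{\overline{\mathbb{C}}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bs}{\overline{\sigma}}

\title{Strengthened large deviations for arbitrary rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $T$ be any rational map of degree at least two and $f$ any continuous potential on its Julia set. We prove that a net of measures satisfies the level-2 large deviation principle with the entropy rate function of $f$ if and only if its large deviation functional is given by the pressure. This removes the hyperbolicity assumption from a theorem of Comman. In the same generality we verify the condition for separated sets, preimages, periodic points and Birkhoff averages. There are two new ingredients. The first, proved with harmonic measure, is that every orbit segment in the Julia set is shadowed in the mean by a preimage of any given point of the Julia set, and by a repelling periodic point. The second, proved with quadratic differentials, is a subexponential bound for the number of periodic points in a Bowen ball. It establishes Hypothesis~H of Przytycki, Rivera-Letelier and Smirnov for all rational maps.
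\end{abstract}

\maketitle

\section{Introduction}

This paper has two purposes. We extend the main theorem of \cite{Com} from hyperbolic rational maps to all rational maps, and we check its hypothesis in the classical examples, with no restriction on the map or on the continuous potential. We describe the general theorem first.

\subsection{The case of arbitrary rational maps}

Let $T$ be a rational map of degree $d\ge2$ with Julia set $J$. Write $C(J)$ for the space of real continuous functions on $J$, $\cM(J)$ for the Borel probability measures on $J$ with the weak$^*$ topology, and $\cM(J,T)$ for the invariant ones. Let $P(T,\cdot)$ be the pressure on $J$ and $h_\mu(T)$ the entropy of $\mu$. To $f\in C(J)$ one associates the function
\begin{equation}\label{rate}
I^f(\mu)=\begin{cases}
P(T,f)-\mu(f)-h_\mu(T)&\text{if }\mu\in\cM(J,T),\\
+\infty&\text{if }\mu\in\cM(J)\setminus\cM(J,T).
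\end{cases}
\end{equation}
Put $\widehat g(\mu)=\mu(g)$. By Varadhan's theorem, a net $(\nu_\alpha)$ of probability measures on $\cM(J)$ can satisfy the large deviation principle with powers $(t_\alpha)$ and rate function $I^f$ only if
\begin{equation}\label{functional}
\lim t_\alpha\log\nu_\alpha\big(e^{\widehat g/t_\alpha}\big)=P(T,f+g)-P(T,f)
\end{equation}
for all $g\in C(J)$. Comman \cite[Theorem 3.3]{Com} proved the converse for hyperbolic $T$. His proof uses hyperbolicity through a theorem of Lopes \cite{Lop}: every invariant measure is a limit, weak$^*$ and in entropy, of unique equilibrium states of H\"older potentials.

Large deviation principles for H\"older potentials were later obtained by Comman and Rivera-Letelier \cite{CRL} for topological Collet--Eckmann maps, and by Li \cite{Li} when the pull-backs of small discs shrink at a summable polynomial rate. These hypotheses exclude indifferent cycles and rotation domains. For an arbitrary map, Pollicott and Sharp \cite{PoS} proved the upper bounds for preimages when $f$ is H\"older and $\sup_Jf<P(T,f)$. Related results for interval maps and for expanding Thurston maps are in \cite{CRT} and \cite{LS}.

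We prove the conclusion of Lopes' theorem for every rational map (Theorem \ref{approx}). It follows that \eqref{functional} always implies the large deviation principle, in the strengthened form where the bounds are computed on equilibrium states of H\"older potentials (Theorem \ref{LDP}). The difficulty lies in the measures with zero Lyapunov exponent, such as those on Cremer cycles, on boundaries of rotation domains or on infinitely renormalizable postcritical sets. Pesin theory gives no inverse branches along their orbits. We show instead that a preimage of a small disc, chosen according to harmonic measure seen from $x\in J$, follows the orbit of $x$ most of the time. This gives a weak specification property valid for all rational maps (Theorem \ref{shadow}).

\subsection{The examples}

For $y\in J$ put $\mu_{y,n}=\frac1n\sum_{k<n}\delta_{T^ky}$ and $S_nf=\sum_{k<n}f\circ T^k$. We obtain the large deviation principle for the distribution of $\mu_{y,n}$ when $y$ is chosen, with weight $e^{S_nf(y)}$, in a maximal separated set, among the preimages of any point of $J$, or among the periodic points in $J$ (Theorem \ref{examples}). We also obtain it when $y$ is distributed according to a conformal measure of $f$ (\S\ref{birkhoff}). In each case $T$ and $f\in C(J)$ are arbitrary.

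For periodic points one must also exclude that exponentially many orbits of period $n$ stay close to each other. Binder, Makarov and Smirnov \cite{BMS} did so for polynomials without indifferent cycles, and asked whether this assumption can be dropped. A weaker statement is Hypothesis~H of \cite{PRS}, which Przytycki \cite{Prz25} proved for quadratic and unicritical polynomials. Theorem \ref{bunch} gives the stronger statement for all rational maps. As a by-product, the geometric pressure can always be computed from periodic points for nonnegative parameters (Remark \ref{H}).

\subsection{Remark on methods and scope}

The passage from Theorem \ref{approx} to Theorem \ref{LDP} is that of \cite{Com}; see \cite{Com17} for its relation with the entropy density of ergodic measures. We deduce entropy density from a theorem of Pfister and Sullivan \cite{PS}, and then use the notion of hyperbolic potential of \cite{IRL}. Lemma \ref{quadratic} is a quantitative version of Epstein's proof of the Fatou--Shishikura inequality \cite{Eps}, which rests on Thurston's contraction principle; sums like \eqref{Q} also appear in Levin's work \cite{Lev}. Lemma \ref{local} is the classical argument of \cite{MP} (see also \cite{Prz90}), and separated sets are counted by Gromov's method \cite{Gro}.

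All our potentials are continuous. When $J$ contains a critical point $\log|T'|$ is not, and for such maps we do not extend the level-1 results of \cite{Com} on Lyapunov exponents.

\subsection{Organization}
Notation and quoted results are collected in \S\ref{prelim}. The shadowing property and the general theorem are proved in \S\ref{general}. Periodic points are counted in \S\ref{periodic}, and \S\ref{section-examples} contains the examples.

\section{Preliminaries}\label{prelim}

We use the chordal metric $\sigma(z,w)=|z-w|(1+|z|^2)^{-1/2}(1+|w|^2)^{-1/2}\le1$ on $\RS$, with open balls $B(x,r)$. We fix $L\ge d$ such that $T$ is $L$-Lipschitz. A \emph{chart at $x$} is the coordinate given by a rotation of the sphere sending $x$ to $0$. On $B(x,1/4)$ its Euclidean distance lies between $\sigma$ and $\frac{16}{15}\sigma$. Let $\omega$ be the spherical area, normalized so that $\omega(B(x,r))=r^2$, and normalize $dd^c$ so that
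\[dd^c\log\sigma(\cdot,w)=\delta_w-\omega .\]
The spherical derivative $\|DT^k\|$ satisfies $(T^k)^*\omega=\|DT^k\|^2\omega$. We put
\[\sigma_n(x,y)=\max_{0\le k<n}\sigma(T^kx,T^ky),\qquad \bs_n(x,y)=\frac1n\sum_{k=0}^{n-1}\sigma(T^kx,T^ky),\]
and $B_n(x,\delta)=\{y\in\RS:\sigma_n(x,y)<\delta\}$. A set is $(n,\delta)$-\emph{separated} if $\sigma_n\ge\delta$ between its distinct points. We use freely the basic properties of Julia sets \cite{Mil} and of Green functions and harmonic measure \cite{Ran}.

Let $(t_\alpha)$ be a net of positive numbers tending to $0$. A net $(\nu_\alpha)$ of Borel probability measures on $\cM(J)$ satisfies the \emph{large deviation principle} with powers $(t_\alpha)$ and lower semi-continuous rate function $I$ if
\[\limsup t_\alpha\log\nu_\alpha(F)\le-\inf_FI,\qquad \liminf t_\alpha\log\nu_\alpha(G)\ge-\inf_GI\]
for all closed $F$ and all open $G$.

The entropy map is affine on $\cM(J,T)$. By Lyubich \cite{Lyu} it is upper semi-continuous, and it attains its maximum $\log d$ at a unique measure $\mu_0$. For $\varphi\in C(J)$ the transfer operator
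\[\cL_\varphi u(z)=\sum_{Ty=z}\deg_y(T)\,e^{\varphi(y)}u(y)\]
acts on $C(J)$. A probability measure which is an eigenvector of $\cL_\varphi^*$ is called \emph{conformal for $\varphi$}. Such a measure exists by the Schauder--Tychonoff theorem. We need the following two results.

\begin{theorem}[Denker--Urba\'nski \cite{DU}; see also \cite{Prz90}]\label{DU}
If $\varphi$ is H\"older continuous and $\sup_J\varphi<P(T,\varphi)$, then $\varphi$ has a unique equilibrium state. This state has a positive continuous density with respect to a conformal measure for $\varphi$.
\end{theorem}

We denote by $\cE'$ the set of equilibrium states of the potentials in Theorem \ref{DU}. The next statement is a special case of \cite[Theorem 2.1]{PS}, since its hypothesis implies the approximate product property of that paper.

\begin{theorem}[Pfister--Sullivan]\label{PS}
Suppose that for every $\eps>0$, every large enough $n$ and every sequence $(x_i)_{i\ge0}$ in $J$, there is $y\in J$ with $\bs_n(T^{in}y,x_i)\le\eps$ for all $i$. Then, given $\mu\in\cM(J,T)$ and $h<h_\mu(T)$, every neighbourhood of $\mu$ contains an ergodic measure of entropy greater than $h$.
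\end{theorem}

\section{Arbitrary rational maps and entropy approximation}\label{general}

The following lemma takes the place of expansion.

\begin{lemma}\label{harmonic}
For every $\eps>0$ there is $C_\eps$ with the following property. Let $n\ge1$, and let $E$ be a closed ball of radius $r\le1/4$ containing no critical value of $T^n$. Then for every $x\in J$ there is $y\in T^{-n}(E)$ such that
\[\sum_{k=0}^{n-1}\sigma(T^kx,T^ky)\le\eps n+C_\eps+\log_d\log(1/r).\]
\end{lemma}

\begin{proof}
We may assume $x\notin T^{-n}(E)$. For $0\le m\le n$, the set $T^{-m}(E)$ is a finite disjoint union of closed Jordan domains with analytic boundaries. Let $\Omega_m$ be its complement. For $w\in\Omega_m$, let $\Gamma_m(\cdot,w)$ be the Green function of $\Omega_m$, extended by $0$, and let $\varpi_{m,w}$ be the harmonic measure. Since $T^k:\Omega_m\to\Omega_{m-k}$ is holomorphic and proper,
\begin{equation}\label{functorial}
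\Gamma_m(z,w)\le\Gamma_{m-k}(T^kz,T^kw),\qquad (T^k)_*\varpi_{m,w}=\varpi_{m-k,T^kw}.
\end{equation}

\emph{Step 1: a bound for the Green functions.} In a chart at the centre of $E$ we have $E=\{|z|\le r'\}$ with $r\le r'\le1$. The function $v_0=\log\max(|z|,r')-\frac12\log(1+|z|^2)$ is continuous on $\RS$. It satisfies $|v_0|\le1+\log(1/r)$, and $dd^cv_0=-\omega$ on $\Omega_0$. Fix a smooth $\psi$ with $dd^c\psi=d^{-1}T^*\omega-\omega$, and put
\[v_j=d^{-j}v_0\circ T^j+\sum_{i<j}d^{-i}\psi\circ T^i .\]
Then $dd^cv_j=-\omega$ on $\Omega_j$, and $\|v_j\|_\infty\le2+2\|\psi\|_\infty$ for $j\ge j_0:=\lceil\log_d\log(1/r)\rceil$. The function $\Gamma_j(\cdot,w)+\log\sigma(\cdot,w)-v_j$ is harmonic in $\Omega_j$ and at most $\|v_j\|_\infty$ on its boundary. Hence, with $C_0=4+4\|\psi\|_\infty$,
\begin{equation}\label{green}
\Gamma_j(z,w)\le C_0-\log\sigma(z,w)\qquad(j_0\le j\le n).
\end{equation}

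\emph{Step 2: the Green function is bounded at some point of each circle.} Put $\delta=1/(4L)$ and let $0<\rho<\delta/2$. If $w\in J$, there is $k$ with $T^k(B(w,\rho))\not\subset\overline B(T^kw,\delta)$, since otherwise the iterates would be normal near $w$. For fixed $k$ this condition is open in $w$. So we can always take $k\le k_\rho$, where $k_\rho$ does not depend on $w$.

Let $s\in[\rho,2\rho]$, and let $k$ be the least integer with $T^k(\overline B(w,s))\not\subset\overline B(T^kw,\delta)$. Then $1\le k\le k_\rho$ and $T^k(\overline B(w,s))\subset\overline B(T^kw,1/4)$. The maximum principle, in a chart at $T^kw$, gives a point $z_s$ with
\[\sigma(z_s,w)=s,\qquad\sigma(T^kz_s,T^kw)>\delta .\]
Suppose that $k_\rho+j_0\le m\le n$ and $w\in J\cap\Omega_m$. By \eqref{functorial} and \eqref{green},
\begin{equation}\label{circle}
\Gamma_m(z_s,w)\le C_1:=C_0+\log(1/\delta)\qquad\text{for all }s\in[\rho,2\rho].
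\end{equation}
Note that $C_1$ does not depend on $\rho$.

\emph{Step 3: harmonic measure is concentrated near $w$.} Let $m$ and $w$ be as in \eqref{circle}. Since $dd^c\Gamma_m(\cdot,w)=\varpi_{m,w}-\delta_w$, we have
\[\Gamma_m(z,w)=\int\log\frac{\sigma(z,y)}{\sigma(z,w)}\,d\varpi_{m,w}(y)+\int\Gamma_m(\cdot,w)\,\omega ,\]
and the last term is nonnegative. Take $z=z_s$ and use $\sigma(z_s,y)\ge|s-\sigma(y,w)|$. This gives
\[\int\log\frac{|s-\sigma(y,w)|}{s}\,d\varpi_{m,w}(y)\le C_1 .\]
For every $b\ge0$, the mean of $\log(|s-b|/s)$ over $s\in[\rho,2\rho]$ is at least $\log^+(b/\rho)-4$; to see this, treat $b\le4\rho$ and $b\ge4\rho$ separately. Averaging over $s$ we get $\int\log^+(\sigma(y,w)/\rho)\,d\varpi_{m,w}(y)\le C_1+4$. Splitting according to whether $\sigma(y,w)\le\sqrt\rho$, we obtain
\begin{equation}\label{concentration}
\int\sigma(y,w)\,d\varpi_{m,w}(y)\le\sqrt\rho+\frac{2(C_1+4)}{\log(1/\rho)} .
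\end{equation}

Choose $\rho$ so that the right-hand side is at most $\eps$. By \eqref{functorial} and \eqref{concentration},
\[\int\sum_{k<n}\sigma(T^kx,T^ky)\,d\varpi_{n,x}(y)=\sum_{k<n}\int\sigma(T^kx,\cdot)\,d\varpi_{n-k,T^kx}\le\eps n+k_\rho+j_0 .\]
Since $\varpi_{n,x}$ is a probability measure on $T^{-n}(E)$, the lemma follows.
\end{proof}

\begin{theorem}\label{shadow}
For every $\eps>0$ there is $n_0$ such that, for all $n\ge n_0$ and $x,z\in J$, there are a point $y\in T^{-n}(z)$ and a repelling fixed point $p$ of $T^n$ with
\[\bs_n(x,y)<\eps\qquad\text{and}\qquad\bs_n(x,p)<\eps .\]
\end{theorem}

\begin{proof}
There are infinitely many repelling cycles, so there is a repelling periodic point $a$ which lies on no critical orbit. Let $q_0$ be its period. Choose $B=B(a,2\tau)$ so small that it misses some cycle of period at least $3$, and that the branch $\gamma$ of $T^{-q_0}$ fixing $a$ is a strict contraction of $B$. There are $b\in B\setminus\{a\}$ and $j$ with $T^{q_0j}b=a$, and $T^{q_0j}$ has a local inverse $\gamma'$ sending $a$ to $b$. For large $j'$, the maps $\gamma_0=\gamma^{j+j'}$ and $\gamma_1=\gamma'\circ\gamma^{j'}$ are branches of $T^{-q}$ on $B$, where $q=q_0(j+j')$, and their images are disjoint subsets of $B$. Fix $N$ with $T^N(B(a,\tau/2))\supset J$.

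Let $0<\eps<\tau$. The inverse branches of iterates of $T$ defined on $B$ all omit the chosen cycle, so they form a normal family. Hence there is $i$ such that each of them maps $B'=\gamma_0^i(B)$ onto a set of diameter less than $\eps$. Fix $\tau'\le1/4$ with $\overline B(a,\tau')\subset B'$.

Given a large $n$, let $\ell$ be the least integer with $2^\ell>(2d-2)n$. The $2^\ell$ compositions of length $\ell$ of $\gamma_0,\gamma_1$ have disjoint images, and $T^n$ has at most $(2d-2)n$ critical values. So for one of these compositions, say $\beta$, the domain $\beta(B)$ contains no critical value of $T^n$. The closed ball $E$ with centre $\beta(a)$ and radius $\tau'L^{-q\ell}$ is connected and is mapped into $B'$ by $T^{q\ell}$. Therefore $E\subset\beta(B')$.

Put $m=n-N-q\ell-qi=n-O(\log n)$. By Lemma \ref{harmonic} there is $y_0\in T^{-m}(E)$ with
\[\sum_{k<m}\sigma(T^{N+k}x,T^ky_0)\le\eps n+C_\eps+O(\log\log n).\]
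Let $\xi$ be the branch of $T^{-m}$ on $\beta(B)$ with $\xi(T^my_0)=y_0$. As $\xi(\beta(a))\in J$, it equals $T^Ny_1$ for some $y_1\in B(a,\tau/2)$. Let $\xi'$ be the branch of $T^{-(m+N)}$ on $\beta(B)$ which sends $\beta(a)$ to $y_1$. Then $T^N\circ\xi'=\xi$, and
\[H=\xi'\circ\beta\circ\gamma_0^i\]
is a branch of $T^{-n}$ on $B$. For $0\le k<m$, the set $T^{N+k}(H(B))=T^k(\xi(\beta(B')))$ contains $T^ky_0$ and has diameter less than $\eps$. Consequently, for $n$ large independently of $x$,
\[\bs_n(x,y)\le3\eps\qquad\text{for all }y\in H(B).\]

The set $H(B)$ contains $y_1$ and has diameter less than $\tau$, so it is relatively compact in $B$. Thus $H$ has an attracting fixed point $p$, which is a repelling fixed point of $T^n$. Finally, given $z\in J$, take $z'\in B$ with $T^Nz'=z$. Then $y=H(z')$ belongs to $T^{-(n+N)}(z)$, and $\bs_{n+N}(x,y)\le3\eps+N/n$. Since $\eps$ is arbitrary, this proves the theorem.
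\end{proof}

We can now extend Lopes' approximation theorem.

\begin{theorem}\label{approx}
For every $\mu\in\cM(J,T)$ there is a sequence $(\mu_i)$ in $\cE'$ such that $\mu_i\to\mu$ and $h_{\mu_i}(T)\to h_\mu(T)$.
\end{theorem}

\begin{proof}
Let $n\ge n_0$, let $(x_i)$ be a sequence in $J$, and let $M\ge1$. Start from any $y_M\in J$, and use Theorem \ref{shadow} to choose $y_i\in T^{-n}(y_{i+1})$ with $\bs_n(x_i,y_i)<\eps$ for $i=M-1,\dots,0$. A limit point of $y_0$ as $M\to\infty$ verifies the hypothesis of Theorem \ref{PS}. Apply that theorem to $(1-t)\mu+t\mu_0$ with $t>0$ small, and use upper semi-continuity. We see that it suffices to treat the case where $\mu$ is ergodic and $h_\mu(T)>0$.

In this case $(\mu,h_\mu(T))$ is an extreme point of the compact convex set
\[\cK=\{(\mu',t):\mu'\in\cM(J,T),\ 0\le t\le h_{\mu'}(T)\}.\]
Let $\mathcal U\subset\{t>0\}$ be an open neighbourhood of this point, and let $\cK'$ be the closed convex hull of $\cK\setminus\mathcal U$. By Milman's converse to the Krein--Milman theorem, $(\mu,h_\mu(T))\notin\cK'$. So there are $\varphi\in C(J)$ and a real number $c$ with
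\[\mu(\varphi)+c\,h_\mu(T)>\max_{(\mu',t)\in\cK'}\big(\mu'(\varphi)+ct\big).\]
Since $(\mu,0)\in\cK'$ we have $c>0$, and we normalize $c=1$. Since the inequality is strict, we may take $\varphi$ Lipschitz.

The left-hand side is at most $P(T,\varphi)$. Hence every equilibrium state $\mu'$ of $\varphi$ satisfies $(\mu',h_{\mu'}(T))\in\mathcal U$. Moreover, $\cK'$ contains $\cM(J,T)\times\{0\}$, so
\[\lim_n\sup_J\tfrac1nS_n\varphi=\max_{\mu'\in\cM(J,T)}\mu'(\varphi)<P(T,\varphi).\]
The Lipschitz function $\frac1nS_n\varphi$ has the same pressure and the same equilibrium states as $\varphi$, and for large $n$ Theorem \ref{DU} applies to it. This gives $\mu'\in\cE'$ with $(\mu',h_{\mu'}(T))\in\mathcal U$.
\end{proof}

The main result follows.

\begin{theorem}\label{LDP}
Let $T$ be any rational map of degree at least $2$, and let $f\in C(J)$. Let $(\nu_\alpha)$ be a net of Borel probability measures on $\cM(J)$, and $(t_\alpha)$ a net of positive numbers tending to $0$. Suppose that \eqref{functional} holds for a dense set of functions $g\in C(J)$.
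\begin{itemize}
\item[a)] The large deviation principle holds for $(\nu_\alpha)$, with powers $(t_\alpha)$ and rate function $I^f$. For every open set $G$ we have $\inf_GI^f=\inf_{G\cap\cE'}I^f$. If $G=\{\Phi<0\}$ for a continuous convex function $\Phi$ on $\cM(J)$, and $G$ meets $\cM(J,T)$, then
\begin{equation}\label{convex}
\lim t_\alpha\log\nu_\alpha(G)=\lim t_\alpha\log\nu_\alpha(\overline G)=-\inf_{\overline G}I^f=-\inf_{G\cap\cE'}I^f .
\end{equation}
If $\mu\in\cM(J,T)$ and $\mathcal G_\mu$ is a local basis at $\mu$ made of such sets, then
\[h_\mu(T)=P(T,f)-\mu(f)+\inf_{G\in\mathcal G_\mu}\lim t_\alpha\log\nu_\alpha(G).\]
\item[b)] The limit points of $(\nu_\alpha)$ are supported on the set of equilibrium states of $f$. If $f$ has only one equilibrium state $\mu_f$, then $\nu_\alpha\to\delta_{\mu_f}$.
\end{itemize}
\end{theorem}

\begin{proof}
Both sides of \eqref{functional} are $1$-Lipschitz in $g$, so it holds for all $g\in C(J)$. The entropy is affine and upper semi-continuous, so the Legendre--Fenchel transform of the right-hand side is $I^f$ (see \cite[Lemma 3.1]{Com}, whose proof uses nothing else). As $\cM(J)$ is compact, the upper bounds follow from \cite[Theorem 4.5.3]{DZ}. They imply $\nu_\alpha(F)\to0$ for every closed set $F$ containing no equilibrium state of $f$. This proves b).

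Let $G$ be open. Theorem \ref{approx} gives $\inf_GI^f=\inf_{G\cap\cE'}I^f$. Let $\mu\in G\cap\cE'$ be the unique equilibrium state of $f+g$. The probability measures
\[\widetilde\nu_\alpha=e^{\widehat g/t_\alpha}\nu_\alpha\big/\nu_\alpha(e^{\widehat g/t_\alpha})\]
satisfy \eqref{functional} with $f+g$ in place of $f$. By b), the $\widetilde\nu_\alpha$-measure of $G\cap\{\widehat g<\mu(g)+\eps\}$ tends to $1$. Therefore
\[\liminf t_\alpha\log\nu_\alpha(G)\ge P(T,f+g)-P(T,f)-\mu(g)-\eps=-I^f(\mu)-\eps ,\]
which proves the lower bounds.

Suppose now that $G=\{\Phi<0\}$ contains an invariant measure $\mu'$. If $\mu\in\overline G$ is invariant, then $(1-t)\mu+t\mu'\in G$ for $0<t\le1$. Since $I^f$ is affine on $\cM(J,T)$, we get $\inf_GI^f=\inf_{\overline G}I^f$, and \eqref{convex} follows. The entropy formula follows from \eqref{convex} and the lower semi-continuity of $I^f$.
\end{proof}

\begin{remark}
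The sets allowed in \eqref{convex} include the traces on $\cM(J)$ of convex open sets of signed measures, and the balls of the usual metrics on $\cM(J)$. In \cite{Com}, \eqref{convex} is stated for every convex, relatively open subset of $\cM(J)$ containing an invariant measure. Some restriction is needed, even for $T(z)=z^2$ and $f=0$. Let $U$ be an open arc around $1$ with $\mu_0(\overline U)<1/4$, and let $O=\bigcup_{n\ge0}\bigcap_{k=n}^{2n}T^{-k}(U)$. This set is open and dense in $J$. Hence $G=\{\mu:\mu(O)>1/2\}$ is convex, open and dense in $\cM(J)$, and it contains $\delta_1$. By the maximal ergodic inequality, $\mu(O)\le2\mu(U)$ for invariant $\mu$. So the invariant measures in $G$ stay away from $\mu_0$, and $\inf_GI^0>0=\inf_{\overline G}I^0$.
\end{remark}

\begin{remark}
Apply Theorem \ref{shadow} to generic points of ergodic measures, which are dense by Theorem \ref{approx}. It follows that, for every rational map, the measures equidistributed on repelling cycles are dense in $\cM(J,T)$.
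\end{remark}

\section{Periodic points in Bowen balls}\label{periodic}

This section is devoted to the following bound.

\begin{theorem}\label{bunch}
For every $\eps>0$ there is $\delta>0$ such that, for all large $n$ and all $x\in J$, the set $B_n(x,\delta)$ contains at most $e^{\eps n}$ fixed points of $T^n$, counted with multiplicity.
\end{theorem}

The analogous statement for preimages is well known.

\begin{lemma}\label{local}
For every $\eps>0$ there are $\delta\in\,]0,1/4[$ and $C_\eps$ such that the following holds for $x\in J$ and $0\le k\le n$. Every point of $\RS$ has at most $C_\eps e^{\eps n}$ preimages under $T^k$ in $B_n(x,\delta)$, counted with multiplicity. In particular,
\begin{equation}\label{area}
\int_{B_n(x,\delta)}(T^k)^*\omega\le C_\eps e^{\eps n}.
\end{equation}
\end{lemma}

\begin{proof}
No critical point in $J$ is periodic. Given $M$, each such point therefore has an open neighbourhood that any orbit visits at most once in $M$ consecutive steps. Choose $\delta$ so that $T$ is injective on $B(w,\delta)$ for every $w\in J$ outside these neighbourhoods. Pull a point back step by step through the balls $B(T^ix,\delta)$. The number of preimages can grow at no more than $(2d-2)(n/M+1)$ steps, each time by a factor of at most $d$. It remains to take $M$ large.
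\end{proof}

To pass from preimages to periodic points, we need to know that $T^n$ is never extremely close to the identity. We first show that $2d+2$ well separated orbits cannot all be nearly periodic with multiplier nearly $1$. Put $K=2d+2$, and let $V$ consist of $\infty$, $T(\infty)$ and the critical values of $T$.

\begin{lemma}\label{quadratic}
There is $C_2>0$ with the following property. Let $n\ge1$, $0<s\le L^{-n}/10$ and $w_1,\dots,w_K\in\C$. Suppose that the $Kn$ points $T^kw_j$, $0\le k<n$, are at mutual chordal distance at least $s$, and that $\sigma(T^kw_j,V)\ge s$ for $0\le k\le n$. Then
\[\eta:=\max_j\big(|T^nw_j-w_j|+|(T^n)'(w_j)-1|\big)\ge s^{C_2n}.\]
\end{lemma}

\begin{proof}
Below, $C$ denotes positive constants independent of $n$, $s$ and the $w_j$. Integrals are taken with respect to Lebesgue measure on $\C$. We may assume $\eta\le s^2$. Let $Z=\{T^kw_j:0\le k<n,\ 1\le j\le K\}$. The images under $T$ of distinct points of $Z$ are at chordal distance at least $s/2$, and $1+|z|^2\le s^{-2}$ on $Z\cup T(Z)$. Since $L^n\le1/s$ and $|(T^n)'(w_j)|\ge1/2$, the chain rule gives
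\begin{equation}\label{derivatives}
s^4\le|(T^k)'(w_j)|\le s^{-3}\qquad(0\le k\le n).
\end{equation}

\emph{Step 1: an almost invariant quadratic differential.} For $c\in\C^K$ put
\begin{equation}\label{Q}
Q(z)=\sum_{j=1}^Kc_j\sum_{k=0}^{n-1}\frac{1}{(T^k)'(w_j)\,(z-T^kw_j)},\qquad Q_*(z)=\sum_{Ty=z}\frac{Q(y)}{T'(y)^2}.
\end{equation}
Three linear conditions on $c$ ensure that $Q(z)=O(z^{-4})$, that is, $Q\,dz^2$ is holomorphic at $\infty$. The push-forward $Q_*dz^2$ is then an integrable meromorphic quadratic differential on $\RS$. Its poles are thus simple, and they lie in $T(Z)$ or at critical values. At most $2d-2$ further linear conditions remove the poles at the critical values. Since $K>3+(2d-2)$, all the conditions have a common nonzero solution. After rescaling and renumbering, $c_1=1=\max_j|c_j|$.

A simple pole of $Q$ at $p\in Z$ with residue $\kappa$ gives a pole of $Q_*$ at $Tp$ with residue $\kappa/T'(p)$. As $Q_*$ vanishes at $\infty$, it is the sum of its principal parts. So the difference $R=Q_*-Q$ telescopes:
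\[R(z)=\sum_{j=1}^Kc_j\left(\frac{1}{(T^n)'(w_j)(z-T^nw_j)}-\frac1{z-w_j}\right).\]
The inequality
\[\left|\frac1{z-w'}-\frac1{z-w}\right|\le2|w-w'|^{1/2}\big(|z-w|^{-3/2}+|z-w'|^{-3/2}\big)\]
shows that the integral of $|R|$ over $\{|z|\le2/s\}$ is at most $s^{-C}\eta^{1/2}$. On the circle $|z|=2/s$ we have $|R|\le C\eta$, and $z^4R(z)$ is holomorphic outside it, including at $\infty$. By the maximum principle, $|R(z)|\le C\eta s^{-4}|z|^{-4}$ there. Hence $\int|R|\le s^{-C}\eta^{1/2}$.

Consider the nonnegative function $\Delta(z)=\sum_{Ty=z}|Q(y)/T'(y)^2|-|Q_*(z)|$. By a change of variables,
\begin{equation}\label{defect}
\int\Delta=\int|Q|-\int|Q_*|\le\int|R|\le s^{-C}\eta^{1/2}.
\end{equation}

\emph{Step 2: two inverse branches.} Put $a=Tw_1$. The ball $B(a,s)$ misses $V$, so it carries $d$ inverse branches of $T$ with disjoint images in $\C$. Let $\gamma_1$ be the one with $\gamma_1(a)=w_1$, and let $\gamma_2$ be another. Put $Q_i=(Q\circ\gamma_i)(\gamma_i')^2$ and $U_0=\{|z-a|\le s/4\}$. We repeatedly use $\sigma(\gamma_i(z),p)\ge\sigma(z,Tp)/L$.

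Taking $p=\infty$ gives $|\gamma_i|\le2L/s$ on $\{|z-a|\le s/2\}$. By Cauchy's estimate and the bound $|T'(y)|\le L(1+|Ty|^2)$, we get $s^C\le|\gamma_i'|\le s^{-C}$ on $U_0$. Taking $p\in Z\setminus\{w_1\}$ shows that $\gamma_i(U_0)$ is at distance at least $s/(4L)$ from $p$. Taking $p=w_1$ shows that $\gamma_1(\partial U_0)$ is at distance at least $s^C$ from $w_1$. Finally, $\gamma_2(U_0)$ misses $B(w_1,s/L)$, because this ball is contained in $\gamma_1(B(a,s))$.

Together with \eqref{derivatives}, these facts give $|Q_2|\le s^{-C}$ on $U_0$ and $|Q_1|\le s^{-C}$ on $\partial U_0$. The only pole of $Q_1$ in $U_0$ is $a$. It is simple, with residue $\kappa=1/T'(w_1)$, and $s^3\le|\kappa|\le s^{-4}$. By the maximum principle, $|Q_1-\kappa/(z-a)|\le s^{-C}$ on $U_0$. We can therefore choose $t=s^C$ so that $U=\{|z-a|<2t\}\subset U_0$ and
\begin{equation}\label{dominate}
\max(1,|Q_2(z)|)\le|Q_1(z)|\le\frac{2|\kappa|}{|z-a|}\qquad(z\in U\setminus\{a\}).
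\end{equation}

\emph{Step 3: $Q$ is small near $\gamma_2(a)$.} The function $F=Q_2/Q_1$ is holomorphic in $U$, with $F(a)=0$ and $|F|\le1$. Since $|1+F|\le1+\operatorname{Re}F+|F|^2/2$, we have on $U$
\[\Delta\ge|Q_1|+|Q_2|-|Q_1+Q_2|\ge1+|F|-|1+F|\ge\tfrac12|F|-\operatorname{Re}F .\]
The integral of $\operatorname{Re}F$ over $U$ vanishes, so \eqref{defect} gives $\int_U|F|\le s^{-C}\eta^{1/2}$. By the sub-mean value inequality and \eqref{dominate}, $|Q_2|\le s^{-C}\eta^{1/2}$ on the circle $|z-a|=t$, and hence inside it. By Koebe's one-quarter theorem, $|Q|\le s^{-C}\eta^{1/2}$ on a Euclidean disc $D'$ with centre $\gamma_2(a)$ and radius $s^C$.

\emph{Step 4: conclusion.} The function $\Pi(z)=Q(z)\prod_{p\in Z}(z-p)$ is a polynomial of degree less than $Kn$, and $|\Pi|\le s^{-Cn}\eta^{1/2}$ on $D'$. A polynomial of degree at most $m$ which is bounded by $1$ on the unit disc is bounded by $|z|^m$ outside it. As $|w_1-\gamma_2(a)|\le s^{-C}$, it follows that $|\Pi(w_1)|\le s^{-Cn}\eta^{1/2}$. On the other hand,
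\[|\Pi(w_1)|=\prod_{p\in Z\setminus\{w_1\}}|w_1-p|\ge s^{Kn}.\]
Thus $\eta\ge s^{Cn}$.
\end{proof}

In the rest of this section, the \emph{disc} $D$ with centre $x$ and radius $r$ is the set $\{|z|<r\}$ in a chart at $x$, and $\lambda D$ is the concentric disc of radius $\lambda r$. Put
\[u_n(z)=\log\sigma(T^nz,z)\le0,\qquad r_n=10^{-3}L^{-n}.\]
There is an absolute constant $C$ such that, for every disc $D$ of radius $r\le r_n$,
\begin{equation}\label{mean}
\frac1{\omega(D)}\int_D|u_n|\,\omega\le C\big(1+|\sup_Du_n|\big).
\end{equation}
Indeed, $T^n(3D)\subset B(T^nx,1/100)$. If $\sigma(T^nx,x)\ge1/10$, then $|u_n|\le\log20$ on $D$. Otherwise, in a chart at $x$, the function $\log|T^nz-z|$ is negative and subharmonic on $3D$, and differs from $u_n$ by less than $1$. The sub-mean value inequality on the Euclidean discs of radius $2r$ centred in $D$ then gives \eqref{mean}.

\begin{lemma}\label{identity}
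There is $A>0$ such that, for every $n\ge1$ and every disc $D$ of radius $r\le r_n$,
\[\sup_{z\in D}\sigma(T^nz,z)\ge r^{An^2}.\]
\end{lemma}

\begin{proof}
We take $A=(C_3+2)(C_2+4)$, where $C_3\ge1$ is an absolute constant chosen below, and argue by induction on $n$. Suppose that $\theta:=\sup_D\sigma(T^nz,z)<r^{An^2}$. We first claim that
\begin{equation}\label{claim}
\sup_D\sigma(T^kz,z)>\frac r{100n}\qquad\text{for }1\le k\le n/2 .
\end{equation}
Assume that this fails for some $k$. Put $S=T^k$ and work in a chart at the centre of $D$. Then $|S(z)-z|\le r/(50n)$ on $D$, so $|S'-1|\le1/(10n)$ on $\frac34D$. For $z\in\frac12D$, the points $S^iz$ with $i\le n$ stay in $\frac34D$. The increments $e_i=S^{i+1}z-S^iz$ satisfy $|e_{i+1}-e_i|\le|e_i|/(10n)$, so $|e_i-e_0|\le|e_0|/2$ for $i<n$. Hence $|S^nz-z|\ge n|e_0|/2$. But $S^n=(T^n)^k$, so $|S^nz-z|\le2k\theta\le n\theta$. Thus $|T^kz-z|\le2\theta$ on $\frac12D$. The induction hypothesis now gives $2\theta\ge(r/2)^{Ak^2}\ge r^{An^2/2}$, a contradiction. This proves \eqref{claim}.

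Since $100n\le1/r$, it follows from \eqref{mean} and \eqref{claim} that the mean of $|u_k|$ over $D$ is at most $C\log(1/r)$ for $1\le k\le n/2$. By Markov's inequality, for a suitable absolute constant $C_3\ge1$ the set
\[W=\{w\in\tfrac12D:\sigma(T^kw,w)\ge r^{C_3n}\text{ for }1\le k\le n/2\}\]
has $\omega(W)\ge\omega(D)/8\ge r^2/10$. Put $s=r^{(C_3+2)n}$, so that $\theta<s^4$.

Let $w\in W$ and $0\le k<l<n$, and suppose that $\sigma(T^kw,T^lw)<s$. Apply $T^{n-k}$ to both points if $l-k\le n/2$, and $T^{n-l}$ otherwise. Using $\sigma(T^nw,w)\le\theta$, we get $\sigma(T^mw,w)\le3L^ns<r^{C_3n}$, where $m=\min(l-k,n-l+k)$. This contradicts $w\in W$. So the points $T^kw$, $0\le k<n$, are at mutual distance at least $s$.

Next, for $v\in\RS$ and $0\le k\le n$, the set $\{w\in D:\sigma(T^kw,v)<s\}$ is contained in $B(T^{n-k}v,2L^ns)$, and so has area at most $r^4$. We choose $w_1,\dots,w_K\in W$ successively, avoiding these sets whenever $v\in V$ or $v$ is one of the first $n$ points of an orbit already chosen. At each step at most $10dn^2$ sets are excluded, and $10dn^2r^4<r^2/10$, so the choice is possible. The points $w_j$ satisfy the hypotheses of Lemma \ref{quadratic}.

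Return to the original coordinate. The set $\{|z-w_j|\le s\}$ is contained in $D$. On it $\sigma(z,\infty)\ge s/3$ and $\sigma(T^nz,\infty)\ge s/6$, so $|T^nz-z|\le18\theta s^{-2}$. By Cauchy's estimate, the number $\eta$ of Lemma \ref{quadratic} is at most $\theta s^{-4}$. Therefore $\theta\ge s^{C_2n+4}\ge r^{An^2}$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bunch}]
Choose $\delta$ so that Lemma \ref{local} holds with $3\delta$. In this proof $C$ may depend on $\eps$ and $\delta$, but not on $n$ or $x$. If $m_n(y)$ denotes the multiplicity of a fixed point $y$ of $T^n$, the Poincar\'e--Lelong formula reads
\[dd^cu_n=\sum_{T^ny=y}m_n(y)\delta_y-\omega-(T^n)^*\omega .\]
Let $\chi_0:[0,1]\to[0,1]$ be smooth, equal to $1$ on $[0,\delta]$ and supported in $[0,2\delta[$. The function $\chi(z)=\prod_{k<n}\chi_0(\sigma(T^kz,T^kx))$ is smooth, equals $1$ on $B_n(x,\delta)$, and is supported in $X=B_n(x,2\delta)$. By the Leibniz rule and the Cauchy--Schwarz inequality, $|dd^c\chi|\le Cn\sum_{k<n}(T^k)^*\omega$. Testing $dd^cu_n$ against $\chi$, we see that the number to be estimated is at most
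\begin{equation}\label{count}
\int_X\big(\omega+(T^n)^*\omega\big)+Cn\sum_{k<n}\int_X|u_n|\,(T^k)^*\omega .
\end{equation}

Put $r=\delta r_n$. Let $D_i$ be the discs of radius $r$ centred at the points of a maximal subset of $X$ with mutual distances at least $r/2$. These discs cover $X$. The discs $2D_i$ have bounded overlap and lie in $B_n(x,3\delta)$. For $k<n$ the set $T^k(2D_i)$ has diameter less than $1/100$. So, in suitable charts, $\|DT^k\|$ is within a factor $2$ of the modulus of a holomorphic function on $2D_i$. Hence
\[\sup_{D_i}\|DT^k\|^2\le\frac C{\omega(D_i)}\int_{2D_i}(T^k)^*\omega .\]
By \eqref{mean} and Lemma \ref{identity}, $\int_{D_i}|u_n|\,\omega\le Cn^3\omega(D_i)$. Multiplying, summing over $i$ and using \eqref{area}, we obtain
\[\int_X|u_n|\,(T^k)^*\omega\le Cn^3\int_{B_n(x,3\delta)}(T^k)^*\omega\le Cn^3e^{\eps n}.\]
Thus \eqref{count} is at most $Cn^5e^{\eps n}$, which is less than $e^{2\eps n}$ for large $n$.
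\end{proof}

\begin{remark}\label{H}
Hypothesis~H asks the following, for each $\eps>0$ and all large $n$: a set of points of period $n$ in $J$ whose $\sigma_n$-diameter is less than $e^{-\eps n}$ has at most $e^{\eps n}$ elements. This is contained in Theorem \ref{bunch}. By \cite[Theorem C]{PRS} (see also \cite[\S1]{Prz25}), we conclude that for every rational map and every $t\ge0$,
\[\limsup_{n\to\infty}\frac1n\log\sum_{y\in J,\ T^ny=y}|(T^n)'(y)|^{-t}=\sup_{\mu\in\cM(J,T)}\Big(h_\mu(T)-t\int\log\|DT\|\,d\mu\Big).\]
\end{remark}

\section{Examples}\label{section-examples}

We now apply Theorem \ref{LDP} with powers $(1/n)$. The atomic examples share the following scheme. Let $J_n\subset J$ be finite, let $m_n:J_n\to[1,+\infty[$ be weights, and for $f\in C(J)$ put
\[Z_n(f)=\sum_{y\in J_n}m_n(y)e^{S_nf(y)},\qquad\nu_{n,f}=\frac1{Z_n(f)}\sum_{y\in J_n}m_n(y)e^{S_nf(y)}\delta_{\mu_{y,n}} .\]
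Then $\nu_{n,f}(e^{n\widehat g})=Z_n(f+g)/Z_n(f)$. So \eqref{functional} holds for all $f$ and $g$ as soon as
\begin{equation}\label{pressure}
\lim\frac1n\log Z_n(\varphi)=P(T,\varphi)\qquad\text{for all }\varphi\in C(J).
\end{equation}

\begin{lemma}\label{criterion}
Suppose that for each $\eps>0$ there is $\delta>0$ such that, for all large $n$ and all $x\in J$:
\begin{itemize}
\item[(i)] some $y\in J_n$ satisfies $\bs_n(x,y)<\eps$;
\item[(ii)] $\sum_{y\in J_n\cap B_n(x,\delta)}m_n(y)\le e^{\eps n}$.
\end{itemize}
Then \eqref{pressure} holds.
\end{lemma}

\begin{proof}
By density we may assume that $\varphi$ is $\Lambda$-Lipschitz. Let $P_n(\delta)$ be the supremum of $\sum_{x\in F}e^{S_n\varphi(x)}$ over the $(n,\delta)$-separated sets $F\subset J$. Both the upper and the lower limit of $\frac1n\log P_n(\delta)$ tend to $P(T,\varphi)$ as $\delta\to0$ \cite[Theorem 9.4]{Wal}.

If $F$ is a maximal $(n,\delta)$-separated set, the balls $B_n(x,\delta)$, $x\in F$, cover $J$. So (ii) gives $Z_n(\varphi)\le e^{(\eps+\Lambda\delta)n}P_n(\delta)$. Since (ii) remains true when $\delta$ decreases, $\limsup\frac1n\log Z_n(\varphi)\le P(T,\varphi)$.

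For the opposite inequality, fix any $\delta>0$ and a partition of $J$ into $M$ sets of diameter less than $\delta$. Let $F$ be $(n,\delta)$-separated, and to each $x\in F$ assign a point $y(x)$ as in (i). There are at most $2\eps n/\delta$ times $k<n$ with $\sigma(T^kx,T^ky(x))\ge\delta/2$. Record these times, together with the elements of the partition containing $T^kx$ at these times. Two points of $F$ with the same $y(x)$ and the same record satisfy $\sigma_n<\delta$, so they coincide. Hence each fibre of $x\mapsto y(x)$ has at most
\[\sum_{i\le2\eps n/\delta}\binom niM^i\le e^{\theta(\eps)n}\]
elements, where $\theta(\eps)\to0$ as $\eps\to0$ with $\delta$ fixed. It follows that $P_n(\delta)\le e^{(\theta(\eps)+\Lambda\eps)n}Z_n(\varphi)$ for large $n$. Let $n\to\infty$, then $\eps\to0$, and finally $\delta\to0$.
\end{proof}

\subsection{Separated sets, preimages and periodic points}

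Since $T$ need not be expansive on $J$, we let the scale of the separated sets tend to $0$.

\begin{theorem}\label{examples}
Let $T$ be any rational map of degree at least $2$, and let $(J_n,m_n)$ be one of the following.
\begin{itemize}
\item[(a)] $J_n$ is a maximal $(n,\eps_n)$-separated subset of $J$, where $\eps_n\to0$ and $\log\eps_n=o(n)$, and $m_n=1$.
\item[(b)] $J_n=T^{-n}(z_n)$ for an arbitrary sequence $(z_n)$ in $J$, and $m_n$ is either $1$ or the local degree of $T^n$.
\item[(c)] $J_n$ is the set of all fixed points of $T^n$ in $J$, or of the repelling ones, and $m_n$ is either $1$ or the multiplicity.
\end{itemize}
Then \eqref{pressure} holds, and for every $f\in C(J)$ the sequence $(\nu_{n,f})$ satisfies all the conclusions of Theorem \ref{LDP} with powers $(1/n)$.
\end{theorem}

\begin{proof}
We check the conditions of Lemma \ref{criterion}. In cases (b) and (c), condition (i) is Theorem \ref{shadow}. Condition (ii) is Lemma \ref{local} in case (b) and Theorem \ref{bunch} in case (c).

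In case (a), condition (i) follows from maximality. For (ii), choose $\delta$ so that Lemma \ref{local} holds with $2\delta$. Using charts at the points $T^kx$, the map $z\mapsto(z,Tz,\dots,T^{n-1}z)$ embeds $B_n(x,2\delta)$ as a closed analytic curve in a polydisc of $\C^n$. By \eqref{area}, this curve has area at most $Cne^{\eps n}$. For large $n$, the Euclidean balls of radius $\eps_n/2$ centred at the images of the points of $J_n\cap B_n(x,\delta)$ are disjoint and lie in the polydisc. By Lelong's inequality, each of them meets the curve in area at least $\pi\eps_n^2/4$. So there are at most $Cn\eps_n^{-2}e^{\eps n}$ such points, which is less than $e^{2\eps n}$ for large $n$.
\end{proof}

Let $\operatorname{dist}$ be a metric defining the topology of $\cM(J)$ and convex in each variable. Taking $f=0$ and $m_n=1$, we get in each of the three cases, and for every $\mu\in\cM(J,T)$,
\[h_\mu(T)=\lim_{\eps\to0}\lim_{n\to\infty}\frac1n\log\operatorname{Card}\{y\in J_n:\operatorname{dist}(\mu,\mu_{y,n})<\eps\}.\]
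By the contraction principle \cite[Theorem 4.2.1]{DZ}, for each $g\in C(J)$ the distribution of $S_ng/n$ satisfies the large deviation principle in $\mathbb R$, with rate function $x\mapsto\inf\{I^f(\mu):\mu(g)=x\}$.

\subsection{Birkhoff averages}\label{birkhoff}

The sequence $(z_n)$ in Theorem \ref{examples} (b) is arbitrary. Hence, for every $\varphi\in C(J)$,
\[\tfrac1n\log\cL_\varphi^n1\to P(T,\varphi)\qquad\text{uniformly on }J.\]
Let $f\in C(J)$, and let $m$ be a conformal measure for $f$, with eigenvalue $\lambda$. For $g\in C(J)$ we have
\[\int e^{S_ng}\,dm=\lambda^{-n}\int\cL_{f+g}^n1\,dm .\]
Taking $g=0$ gives $\log\lambda=P(T,f)$. So the distributions of $\mu_{y,n}$ under $m$ satisfy \eqref{functional}, and all the conclusions of Theorem \ref{LDP} hold for them. If $f$ is H\"older and $\sup_Jf<P(T,f)$, Theorem \ref{DU} allows us to replace $m$ by the equilibrium state of $f$. In particular, Lopes' large deviation principle \cite{Lop} for the measure of maximal entropy holds for every rational map, with rate function $\log d-h_\mu(T)$ on $\cM(J,T)$.

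\end{document}
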